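# Deformation finiteness fails for real algebraic threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a complex deformation class of smooth projective varieties can contain infinitely many real deformation classes. For example, every lens space $L(4j,1)$ is the real locus of a real structure on a smooth degeneration of $(\mathbb P^1)^3$. This gives a negative answer to the deformation finiteness problem in every dimension $\ge 3$. We also classify up to deformation the real rank-two bundles with given determinant on any real projective surface, and list all real deformation classes in an infinite series of complex deformation classes of threefolds. The same method answers a question of Asok, Kebekus and Wendt on $\mathbb A^1$-$h$-cobordism.

## 1. Introduction

A *real variety* is a compact Kähler manifold with an antiholomorphic involution, whose fixed set is the *real locus*. A *deformation* is a proper holomorphic submersion onto a disc, with Kähler fibres. It is *real* if it carries an antiholomorphic involution covering complex conjugation. Chains of deformations define complex deformation classes. Chains of real deformations, using the fibres over real points, define real deformation classes. The topology of the real locus is constant on a real class.

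The following problem is studied in the work of Degtyarev, Itenberg and Kharlamov; see [Kh, §3.2], [DIK1] and [DIK2, §1].

> **Deformation finiteness problem.** Does each complex deformation class contain only finitely many real deformation classes?

### Previous results

The answer is yes for curves (Klein) and for surfaces ([Kh, §3.2]; see [DK] for rational surfaces). It is yes for hyperkähler manifolds [DIK1]. Boundedness gives finiteness among Fano manifolds and among canonically polarized manifolds. In every dimension, the Smith inequality bounds the mod 2 Betti numbers of the real loci in a given complex class. To my knowledge, the general problem was open in every dimension $\ge3$.

A single projective variety can have infinitely many non-isomorphic real structures. Lesieutre [Le] gave the first example, and Dinh, Oguiso and Yu [DOY] found a rational surface with this property. These results concern isomorphism classes. For a surface, the structures still fall into finitely many deformation classes. In the affine setting, infinitely many real forms were obtained from vector bundles on the 2-sphere in [DFM].

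### New results

Let $Q_{4n}\subset S^3$ be the binary dihedral group of order $4n$.

**Theorem 1.** *Let $X$ be one of the threefolds below, and let $j\ge1$. There is a smooth projective family $\mathcal X\to\mathbb A^1_{\mathbb C}$ such that $\mathcal X_t\cong X$ for all $t\neq0$, and $\mathcal X_0$ has a real structure with the indicated real locus.*

| $X$ | real locus of $\mathcal X_0$ |
|---|---|
| $\mathbb P^1\times\mathbb P^1\times\mathbb P^1$ | $L(4j,1)$ |
| the blow-up of $\mathbb P^3$ at a point | $S^3/Q_{16j}$ |
| the flag variety $\mathbb P(T_{\mathbb P^2})$ | $S^3/Q_{16j-8}$ |

*Consequently, for every $n\ge3$, the complex deformation class of $X\times\mathbb P^{n-3}$ contains real varieties whose real loci have infinitely many different fundamental groups. Deformation finiteness fails in every dimension $n\ge3$.*

Dimension three is the smallest possible. The individual three-manifolds are familiar as real components of uniruled threefolds [Ko, HM]. What is new is that infinitely many occur in one complex deformation class.

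The examples come from a general classification. Let $S$ be a smooth, geometrically connected, projective surface over $\mathbb R$, and let $\Sigma_1,\dots,\Sigma_r$ be the components of $S(\mathbb R)$. Fix a real line bundle $L$ and an integer $c$.

A *bundle of type $(L,c)$* is a rank-two algebraic vector bundle $E$ with $c_2(E)=c$, together with an isomorphism $\det E\cong L$. It is *real* if these data are defined over $\mathbb R$. Deformations and real deformations of such bundles are defined using holomorphic bundles on $S\times\text{disc}$, and they induce deformations of the threefolds $\mathbb P(E)$.

The real part $E_{\mathbb R}$ of a real bundle has a twisted Euler class
$$e(E)=(e_1,\dots,e_r)\in\bigoplus_i\Gamma_i,\qquad \Gamma_i=H^2(\Sigma_i;\mathbb Z_L),$$
where $\mathbb Z_L$ is the orientation system of $L_{\mathbb R}$. We have $\Gamma_i\cong\mathbb Z$ if $w_1(L_{\mathbb R}|_{\Sigma_i})=w_1(\Sigma_i)$, and $\Gamma_i\cong\mathbb Z/2$ otherwise.

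**Theorem 2.**

(a) *Any two complex bundles of type $(L,c)$ are deformation equivalent.*

(b) *Two real bundles of type $(L,c)$ are real deformation equivalent if and only if their Euler classes are equal.*

(c) *A class $(e_1,\dots,e_r)$ occurs if and only if $\sum e_i\equiv c \pmod 2$.*

For $S=\mathbb P^2$, part (a) is due to Strømme [St]. On real affine surfaces, Euler classes appear in the isomorphism classification of bundles [BO, Ler].

By Theorem 2, the threefolds $\mathbb P(E)$ over $\mathbb P^2$ with $c_1(E)=1$ and $c_2(E)=c$ lie in a single complex deformation class $\mathcal D_c$. The blow-up of $\mathbb P^3$ at a point lies in $\mathcal D_0$, and the flag variety lies in $\mathcal D_1$.

**Theorem 3.** *Two real varieties in $\mathcal D_c$ are real deformation equivalent if and only if their real loci are homeomorphic. The real loci that occur are exactly:*

- *$S^3/Q_{8e}$, for all $e\ge1$ with $e\equiv c\pmod 2$;*
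- *$\mathbb{RP}^3\#\mathbb{RP}^3$, if $c$ is even;*
- *$S^3$ and $\varnothing$, if $c=1$.*

Finally, call two bundles on $\mathbb P^2$ *$\mathbb A^1$-concordant* if they are joined by a chain of vector bundles on $\mathbb P^2\times\mathbb A^1$.

**Theorem 4.** *Over an algebraically closed field of characteristic $\ne2$, any two rank-two bundles on $\mathbb P^2$ with equal Chern classes are $\mathbb A^1$-concordant. Hence the projectivizations of two rank-two bundles on $\mathbb P^2$ are $\mathbb A^1$-$h$-cobordant if and only if they are $\mathbb A^1$-weakly equivalent.*

Asok, Kebekus and Wendt proved this when the Chern classes are those of a split bundle, and left the general case open [AKW, §1.2].

### Method

Our argument resembles the approach of Finashin and Kharlamov to real affine cubic surfaces [FK, §§2.2–3.1 and 4.2]. They encode a surface by a conjugation-invariant configuration of six points on a cubic curve. By moving the points, they show that only the distribution $(a,b)$ of the real points between the two real components matters. They then find the relations between distributions.

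We encode a threefold $\mathbb P(E)$ by a configuration of points in a $\mathbb C^*$-bundle over $S$. In the main examples, the real locus of this bundle again has two components. A collision of two real points gives the relation $(a+1,b+1)\sim(a,b)$, so the invariant is $a-b$.

A key ingredient is Lemma 6. It lets us make the number of points arbitrarily large without leaving the complex deformation class.

## 2. Weighted configurations

In this section, $S$ is a smooth, geometrically connected, projective surface over a field $\Bbbk$, which is either $\mathbb R$ or algebraically closed. Fix a line bundle $M$ with
$$H^1(S,M)=H^2(S,M)=0.$$
We omit pullbacks from the notation.

Let $s$ be a section of a rank-two bundle $V$ whose zero scheme $Z$ has codimension two. Write locally $s=u\epsilon_1+v\epsilon_2$. The *Jacobian*
$$J(s)=[u]\wedge[v]\otimes(\epsilon_1\wedge\epsilon_2)$$
is independent of the frame and generates $\bigwedge^2(I_Z/I_Z^2)\otimes\det V$. For a unit $f$ we have $J(fs)=f^2J(s)$.

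A *weighted configuration* $(Z,\omega)$ is a finite local complete intersection subscheme $Z\subset S$, with a generator $\omega$ of $\bigwedge^2(I_Z/I_Z^2)\otimes M^{-1}$. A family of these over $T$ is defined in the same way, with $Z\subset S\times T$ finite and flat over $T$. If $Z$ is reduced, then $\omega$ assigns to each $p\in Z$ a nonzero vector in the fibre of
$$\Theta=K_S\otimes M^{-1}.$$

The next lemma is the Hartshorne–Serre correspondence; see [Ar] or [AKW, §2.1].

**Lemma 5.** *Let $(Z,\omega)$ be a family of weighted configurations over a smooth affine variety $T$. There is a rank-two bundle $G=G(Z,\omega)$ on $S\times T$, with an isomorphism $\det G\cong M^{-1}$ and a section having zero scheme $Z$ and Jacobian $\omega$. These data are unique up to isomorphism and commute with restriction to fibres.*

*Proof.* By the Koszul complex, such data are the same as extensions
$$0\to\mathcal O\to G\to I_Z\otimes M^{-1}\to0$$
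with $G$ locally free. Since $H^1(S\times T,M)=H^2(S\times T,M)=0$, the local-to-global sequence gives
$$\operatorname{Ext}^1(I_Z\otimes M^{-1},\mathcal O)\cong H^0\Big(Z,\ \textstyle\bigwedge^2(I_Z/I_Z^2)^\vee\otimes M\Big).$$
By Serre's criterion, $G$ is locally free exactly when the corresponding section is a generator. In that case this section is the inverse of the Jacobian, with a fixed sign convention for the isomorphism. This proves existence and uniqueness. Uniqueness over a point gives the last assertion. ∎

Let $W_N$ be the variety of weighted configurations of length $N$. It is an open subset of a vector bundle of rank $N$ over the open local complete intersection locus of $\operatorname{Hilb}^N(S)$. By Fogarty's theorem [Fo], it is smooth and geometrically irreducible. Applying Lemma 5 to its affine open subsets gives two facts.

- **(C)** Over $\mathbb C$, the bundles $G(w)$ with $w\in W_N(\mathbb C)$ are all deformation equivalent.
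- **(R)** Over $\mathbb R$, the real deformation class of $G(w)$ is a locally constant function of $w\in W_N(\mathbb R)$.

The following monad construction brings an arbitrary bundle into this form.

**Lemma 6.** *Let $V$ be a rank-two bundle with $\det V=M$. Let $s\in H^0(V)$ have finite zero scheme $Z$, and let $g\in H^0(M)$ be nowhere zero on $Z$. There is a rank-two bundle $\mathcal V$ on $S\times\mathbb A^1_\Bbbk$ with $\det\mathcal V=M$ such that, compatibly with determinants,*
$$\mathcal V_t\cong V\quad(t\ne0),\qquad \mathcal V_0\cong G\big(Z,\,g^{-2}J(s)\big)\otimes M.$$

*Proof.* Give $\mathcal O\oplus V\oplus M$ the nondegenerate $M$-valued alternating form
$$\langle(u,v,w),(u',v',w')\rangle=v\wedge v'+wu'-uw'.$$
The section $\nu=(t,s,g)$ vanishes nowhere on $S\times\mathbb A^1$. Therefore
$$\mathcal V=\nu^\perp/\mathcal O\nu,\qquad\text{where}\quad \nu^\perp=\{(u,v,w): gu+s\wedge v-tw=0\},$$
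is a vector bundle of rank two. The induced form identifies $\det\mathcal V$ with $M$.

For $t\neq0$, the map $v\mapsto(0,v,t^{-1}s\wedge v)$ preserves the forms. It is therefore an isomorphism $V\to\mathcal V_t$.

For $t=0$, the map $w\mapsto(0,0,w)$ defines a section $\gamma$ of $\mathcal V_0\otimes M^{-1}$. It vanishes at a point exactly when $\nu=(0,s,g)$ lies in the third summand there, that is, at the points of $Z$.

On the neighbourhood $\{g\ne0\}$ of $Z$, the map
$$v\mapsto(-g^{-1}s\wedge v,\ v,\ 0)$$
is a form-preserving isomorphism $V\to\mathcal V_0$. It sends $-wg^{-1}s$ to $(0,0,w)-wg^{-1}\nu$. Under this isomorphism, therefore, $\gamma=-g^{-1}s$. So $\gamma$ has zero scheme $Z$ and Jacobian $g^{-2}J(s)$. Now apply the uniqueness in Lemma 5. ∎

The square $g^2$ here parallels the theorem of Swan and Towber that a unimodular row $(a,b,c^2)$ is completable [ST].

## 3. Proof of Theorem 2

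### Reduction to configurations

Choose a real ample line bundle $A$. For large $m$, put
$$B=A^{\otimes 2m},\qquad M=L\otimes B^{\otimes2},\qquad N=c+L\cdot B+B\cdot B.$$
Then $H^1(M)=H^2(M)=0$, the bundle $M$ is globally generated, and $N\equiv c\pmod2$. Moreover $N\to\infty$ with $m$.

For $w\in W_N$, define $E(w)$ by
$$E(w)\otimes B=G(w)\otimes M\cong G(w)^\vee.$$
The right side has determinant $M$ and second Chern number $N$. Hence $E(w)$ has type $(L,c)$.

Let $E$ be any bundle of type $(L,c)$. For all large $m$, the bundle $V=E\otimes B$ is globally generated. A general section $s$ then has a reduced zero scheme $Z$ of length $N$, and a general $g\in H^0(M)$ is nowhere zero on $Z$. If $E$ is real, we can take $s$ and $g$ real, since real sections are Zariski dense. Lemma 6 gives:

> $(*)$ For all large $m$, the bundle $E$ is deformation equivalent to some $E(Z,\omega)$ with $Z$ reduced. If $E$ is real, the configuration and the deformation can be taken real.

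Part (a) follows from $(*)$ and (C), using the same $m$ for both bundles.

### The Euler class

Let $(Z,\omega)$ be real, with $Z$ reduced, and write $G=G(Z,\omega)$. A metric identifies $G_{\mathbb R}^\vee$ with $G_{\mathbb R}$, and $B_{\mathbb R}$ is oriented because $B$ is a square. So $E(Z,\omega)$ has the same Euler class as $G$. We compute it from the distinguished section of $G$, whose real zeros are the points $p\in Z(\mathbb R)$, with Jacobians $\omega_p$.

Let $\Theta_i^\times$ be the real line bundle $\Theta_{\mathbb R}|_{\Sigma_i}$ with its zero section removed. There are two cases.

- If $\Gamma_i\cong\mathbb Z$, then $\Theta_i^\times$ has two components, corresponding to the two generators of $\Gamma_i$. If they contain $a_i$ and $b_i$ of the weights, then $e_i=a_i-b_i$.
- If $\Gamma_i\cong\mathbb Z/2$, then $\Theta_i^\times$ is connected, and $e_i=\#(Z\cap\Sigma_i)\bmod 2$.

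Non-real points come in pairs, so $\sum e_i\equiv N\equiv c\pmod 2$. By $(*)$, this congruence holds for every real bundle of type $(L,c)$.

Conversely, let $(e_i)$ satisfy the congruence. Write $|e_i|\in\{0,1\}$ in the $\mathbb Z/2$ case, and take $m$ so large that $N\ge\sum|e_i|$. Place $|e_i|$ points on $\Sigma_i$, with real weights of the required sign. Complete the configuration by conjugate pairs of points with conjugate weights. The resulting bundle has Euler class $(e_i)$, which proves (c).

### Moving the points

The Euler class is constant in a real deformation. By $(*)$ and (R), part (b) therefore reduces to the following claim: *two reduced real configurations of length $N$ with the same Euler class are joined by a path in $W_N(\mathbb R)$.*

We use two moves. The first moves distinct points and their nonzero weights continuously and equivariantly.

The second is a collision. Take real local coordinates $x,y$ and a real local frame $\mu$ of $M^{-1}$, away from the other points. For small real $\tau$, put
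$$Z_\tau=\{x^2-\tau=y=0\},\qquad \omega_\tau=[x^2-\tau]\wedge[y]\otimes\mu.$$
Together with the other $N-2$ points, this is a path in $W_N(\mathbb R)$, including at $\tau=0$. For $\tau>0$ it has two real points, with weights $\pm2\sqrt\tau\,dx\wedge dy\otimes\mu$ of opposite signs. For $\tau<0$ it has a conjugate pair.

Suppose $p,q\in Z\cap\Sigma_i$ are distinct, and either $\Theta_i^\times$ is connected or $\omega_p,\omega_q$ lie in different components. Removing the fibres over finitely many points does not disconnect any component of $\Theta_i^\times$. So the first move brings $q$ close to $p$, with a weight of the opposite sign in a local trivialization. We can then put the pair in the position $(Z_\tau,\omega_\tau)$ and make it non-real.

Repeat this as long as possible. We end with exactly $|e_i|$ points on each $\Sigma_i$, with all their weights in the component of $\Theta_i^\times$ determined by $e_i$.

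Any two such configurations are joined by the first move. Indeed, configuration spaces of connected manifolds of dimension $\ge2$ are connected. This applies to each $\Sigma_i$ and to $(S(\mathbb C)\smallsetminus S(\mathbb R))/\mathrm{conj}$. The weight at a real point ranges over a half-line, except for a single point in a connected $\Theta_i^\times$. The weights at a conjugate pair range over $\mathbb C^*$. This proves (b). ∎

## 4. Proof of Theorem 1

Theorem 2 already gives infinitely many real classes in one complex class. We now show that each example is reached by a single degeneration.

**Proposition 7.** *Assume that $H^2(S,\mathcal O_S)=0$, that $S(\mathbb R)$ is nonempty and connected, and that $\Gamma_1\cong\mathbb Z$. Let $E$ be a real bundle of type $(L,c)$, and let $e\equiv c\pmod2$. There is a bundle $\mathcal E$ on $S_{\mathbb C}\times\mathbb A^1$ such that $\mathcal E_t\cong E_{\mathbb C}$ for $t\neq0$, and $\mathcal E_0$ is the complexification of a real bundle of type $(L,c)$ with Euler number $e$.*

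*Proof.* Fix $|e|$ real points and use the notation of §3. For large $m$, the bundle $V=E\otimes B$ is globally generated, $H^1(V)=0$, and its real sections realize arbitrary real 1-jets at the chosen points.

Take a real section with nondegenerate zeros at these points. A small general real perturbation $s$ has a finite reduced zero scheme $Z$, with $\rho\ge|e|$ real points. We have $\rho\equiv N\equiv e\pmod2$. So there is a real weight $\omega$ on $Z$ with distribution
$$(a,b)=\Big(\frac{\rho+e}2,\frac{\rho-e}2\Big).$$
The real bundle $E(Z,\omega)$ has Euler number $e$.

For each $p\in Z(\mathbb C)$, choose a complex square root $g_p\in M_p$ of $J(s)_p/\omega_p\in M_p^{\otimes2}$. The Koszul sequence
$$0\to\mathcal O\to V\to I_Z\otimes M\to0$$
gives $H^1(I_Z\otimes M)=0$. Hence some complex section $g$ of $M$ takes the values $g_p$. Then $g^{-2}J(s)=\omega$. Apply Lemma 6 over $\mathbb C$ and set $\mathcal E=\mathcal V\otimes B^{-1}$. ∎

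The section $g$ is in general not real. It is purely imaginary at exactly those real zeros of $s$ whose sign we reverse.

The real locus of $\mathbb P(E)$ is the circle bundle $\mathbb P(E_{\mathbb R})$. If $E$ has Euler number $e$, this circle bundle has Euler number $2e$. We need two cases.

- Over $S^2$, it is the lens space $L(2|e|,1)$ when $e\neq0$.
- Over $\mathbb{RP}^2$, with $L=\mathcal O(1)$, it is $S^3/Q_{8|e|}$ when $e\ne0$, and $\mathbb{RP}^3\#\mathbb{RP}^3$ when $e=0$.

For the second case, recall that circle bundles over $\mathbb{RP}^2$ with orientable total space are classified by the absolute value of the twisted Euler number. The bundle $S^3/Q_{4n}\to S^3/\mathrm{Pin}(2)=\mathbb{RP}^2$ has number $\pm n$, since its pullback to $S^2$ is $L(2n,1)$.

Now apply Proposition 7 to the following data, and put $\mathcal X=\mathbb P(\mathcal E)$.

| $S$ | $E$ | $c$ | $e$ |
|---|---|---|---|
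| $\{x^2+y^2+z^2=w^2\}\subset\mathbb P^3$ | $\mathcal O\oplus\mathcal O$ | $0$ | $2j$ |
| $\mathbb P^2$ | $\mathcal O\oplus\mathcal O(1)$ | $0$ | $2j$ |
| $\mathbb P^2$ | $T_{\mathbb P^2}(-1)$ | $1$ | $2j-1$ |

This gives the three rows of Theorem 1. Taking the product with $\mathbb P^{n-3}$ multiplies the real loci by $\mathbb{RP}^{n-3}$, and their fundamental groups remain pairwise non-isomorphic as $j$ varies. ∎

The failure is not confined to rational varieties.

**Corollary 8.** *For every smooth projective real surface $S$ with $S(\mathbb R)\neq\varnothing$, the complex deformation class of $\mathbb P(T_S)$ contains infinitely many real deformation classes.*

*Proof.* Here $L=K_S^{-1}$, so $\Gamma_1\cong\mathbb Z$. By Theorem 2, the number $|e_1|$ is unbounded in this complex class. Let $e_1\ne0$. The real component over $\Sigma_1$, or a double cover of it, is an oriented circle bundle over an oriented surface. The torsion of its first homology has order $2|e_1|$ or $4|e_1|$, respectively. A closed manifold has finitely many components and finitely many double covers, so infinitely many real loci occur. ∎

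## 5. Proof of Theorem 3

Let $\pi:\mathbb P(E)\to\mathbb P^2$ have $c_1(E)=1$ and $c_2(E)=c$. Let $h$ be the pullback of the class of a line, and let $\zeta$ be the tautological class, with $\pi_*\mathcal O(\zeta)=E$. Then
$$h^3=0,\qquad h^2\zeta=h\zeta^2=1,\qquad \zeta^3=1-c,\qquad -K=2(h+\zeta).\tag{1}$$
In particular $(-K/2)^3=7-c$.

**Step 1: every $Y\in\mathcal D_c$ is of this form.**

Deformations preserve the cohomology ring and the Chern classes. So $Y$ is simply connected, $b_2=2$, $b_3=0$, $\chi(\mathcal O_Y)=1$, and $K_Y$ is divisible by 2. Since $Y$ is Kähler and $b_2=2$, we have $h^{2,0}=0$. Thus $Y$ is projective and $\operatorname{Pic}Y=H^2(Y;\mathbb Z)$.

A smooth projective threefold with nef canonical class has $\chi(\mathcal O)\le0$ [Mi]. So $Y$ has an extremal contraction. No curve on $Y$ has odd canonical degree, and Mori's classification [Mo] leaves three possibilities.

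*(i) A fibration over a curve.* The class $xh+y\zeta\neq0$ of a fibre would have square zero. By (1), this means
$$2xy+y^2=0,\qquad x^2+2xy+(1-c)y^2=0.$$
If $y=0$, then $x=0$. If $y=-2x$, then $(1-4c)x^2=0$. So this case does not occur.

*(ii) The blow-up of a point on a smooth projective threefold $Y'$.* Then $b_2(Y')=1$ and $\chi(\mathcal O_{Y'})=1$, so $Y'$ is Fano. It has even index and $b_3=0$. By Iskovskikh's classification [IP], it is $\mathbb P^3$ or the quintic del Pezzo threefold. In the latter case the cubic form of $Y$ is $5x^3+y^3$. This form has no nontrivial rational zero, contradicting $h^3=0$. So $Y'=\mathbb P^3$ and $Y=\mathbb P(\mathcal O\oplus\mathcal O(1))$.

*(iii) A smooth $\mathbb P^1$-fibration over a smooth projective surface.* The base is simply connected with $b_2=1$, so it is $\mathbb P^2$ by Yau's theorem [Y]. The Brauer group of $\mathbb P^2_{\mathbb C}$ vanishes, so $Y$ is the projectivization of a vector bundle.

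Thus $Y=\mathbb P(E)$ over $\mathbb P^2$. Divisibility of $K_Y$ forces $c_1(E)$ to be odd, and we twist so that $c_1(E)=1$. Then $(-K_Y/2)^3=7-c$ gives $c_2(E)=c$.

A real structure $\sigma$ on $Y$ permutes the two extremal rays of the closed cone of curves. One of these is spanned by the fibres of $\pi$.

**Step 2: $\sigma$ preserves the rays.**

Then $\sigma$ descends to a real structure on $\mathbb P^2$, which is standard in suitable coordinates. The line bundle $\mathcal O(\zeta)=\mathcal O(-K_Y/2-h)$ is isomorphic to its conjugate. So $\sigma$ lifts to an antilinear map of $\mathcal O(\zeta)$, and hence of $E$, with square $\pm1$.

If the square were $-1$, the cohomology groups of $E|_\ell$ on a real line $\ell$ would be quaternionic, hence of even complex dimension. But $\chi(E|_\ell)=3$. So $(Y,\sigma)$ is the projectivization of a real bundle of type $(\mathcal O(1),c)$.

Changing the sign of the isomorphism $\det E\cong\mathcal O(1)$ changes the sign of $e=e(E)$, so we may assume $e\ge0$. By Theorem 2, the number $e$ determines the real deformation class, and exactly the values $e\equiv c\pmod 2$ occur. By §4, the real locus is $S^3/Q_{8e}$ for $e>0$ and $\mathbb{RP}^3\#\mathbb{RP}^3$ for $e=0$. It therefore determines $e$.

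**Step 3: $\sigma$ exchanges the rays.**

Then $\pi'=\mathrm{conj}\circ\pi\circ\sigma$ is a second holomorphic $\mathbb P^1$-fibration over $\mathbb P^2$. Let $h'$ be the pullback of a line under $\pi'$.

The involution $-\sigma^*$ of $H^2(Y)$ preserves the cubic form, fixes $h+\zeta$, and exchanges the distinct classes $h$ and $h'$. Hence $h+h'=y(h+\zeta)$, where $y=h^2h'>0$. By (1), the equality $hh'^2=h^2h'$ reads $3y^2-2y=y$. So $y=1$ and $h'=\zeta$. Now $h'^3=0$ gives $c=1$.

The map $(\pi,\pi'):Y\to\mathbb P^2\times\mathbb P^2$ is finite, since $h+h'$ is positive on both rays. Since $h^2h'=hh'^2=1$, it is birational onto a divisor $\{u^{\mathsf T}Cv=0\}$ of bidegree $(1,1)$. All fibres of $\pi$ are curves, so $C$ is invertible. The divisor is then smooth, and the map is an isomorphism onto it.

By construction, $\sigma(u,v)=(\bar v,\bar u)$. After rescaling, $C$ is therefore Hermitian, and we may take $C=\operatorname{diag}(1,1,\pm1)$. This gives exactly two real varieties, with real loci
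$$\{|u_0|^2+|u_1|^2\pm|u_2|^2=0\}\subset\mathbb{CP}^2.$$
These are $\varnothing$ and $S^3$. Neither occurs in Step 2. ∎

## 6. Proof of Theorem 4

Twist both bundles by the same large $\mathcal O(m)$. They then have a common very ample determinant $M$ and a common second Chern number $N\ge2$. General sections have reduced finite zero schemes, in any characteristic, by Kleiman's theorem (see [AKW, §2.2]).

By Lemma 6, it suffices to show that any two bundles $G(Z,\omega)$ with $Z$ reduced of length $N$ are concordant. Choose an affine chart $\mathbb A^2$ containing both configurations, and trivialize $M$ on it. Write the weights as $\omega_i\,dx\wedge dy$ with $\omega_i\in\Bbbk^*$. By Lemma 5, a family of weighted configurations over $\mathbb A^1$ gives a concordance.

*The positions do not matter.* Given two ordered configurations, choose independent linear forms $u,v$, with $u$ injective on the first and $v$ injective on the second. Interpolate the $v$-coordinates linearly, and then the $u$-coordinates, keeping the $\omega_i$ constant. The points remain distinct for all values of the parameter.

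*The weights do not matter.* Put $N-2$ of the points off the line $y=0$. For $(\alpha,\beta)\in\mathbb A^2$, set
$$R=1+\alpha x,\qquad P=x^2+\beta R.$$
The polynomial $P$ is monic, and $R$ is a unit modulo $P$. So the subscheme $\{P=y=0\}$ with weight $R^{-1}[P]\wedge[y]$, together with the other points, is a family over all of $\mathbb A^2$. (Compare Cazanave's homotopies of rational functions [Ca].) Any two of its members are concordant.

Let $b\neq0$ and $r\ne0,1$. For $\beta=rb^2$ and $\alpha=-(r+1)/(rb)$, the roots of $P$ are $rb$ and $b$. The weights $P'/R$ at these roots are
$$\omega_1=\frac{(1-r)\,b}{r},\qquad\omega_2=r(r-1)\,b.$$
Every pair in $(\Bbbk^*)^2$ arises in this way: choose $r\ne1$ with $r^2=-\omega_2/\omega_1$, and solve for $b$. Thus any two weights can be replaced by any other two, and all weights can be made equal to 1. This proves the first assertion.

By [AKW, Theorem 1.1], $\mathbb A^1$-weakly equivalent projectivizations come from bundles whose Chern classes agree after a twist. Concordant bundles have $\mathbb A^1$-$h$-cobordant projectivizations [AKW, §6]. Conversely, $\mathbb A^1$-$h$-cobordant varieties are weakly equivalent by definition. ∎

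**Remark.** The complex variety $\mathcal X_0$ in Theorem 1 depends on $j$. We do not address the related question of Laszlo and Viterbo [LV] on the real loci of complex varieties of bounded degree.
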